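\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Wl}{\mathfrak{W}}
\newcommand{\cat}[1]{\mathcal{#1}}
\newcommand{\cns}{\mathcal{C}_{\mathrm{NS}}(\g,k)}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Tor}{\mathrm{Tor}}
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{facts}[thm]{Facts}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\title{Landau-Ginzburg/Conformal Field Theory Correspondence for All Simple Lie Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The tensor equivalence between representations of the $N=2$ minimal models and matrix bifactorisations of $x^d$ belongs to the Lie algebra $\mathfrak{sl}_2$. We extend it to the Kazama-Suzuki model $G_k/T$ of every simple Lie algebra at every positive integer level. The potential is a Fermat polynomial whose variables satisfy quantum Serre relations.

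We also show that the rational boundary conditions generate all matrix factorisations of this potential, and that the morphisms between them reproduce the chiral primaries with their charges. The proofs use a module tensor category structure and a reduction to one variable.
\end{abstract}

\section{Introduction}

We prove a Landau-Ginzburg/Conformal Field Theory (LG/CFT) correspondence for the Kazama-Suzuki model \cite{KS} of the flag manifold $G/T$, for any simple Lie algebra $\g$ and any level $k\geq 1$. The correspondence originates in the description of $N=2$ superconformal theories by potentials \cite{VW,LVW}. In categorical form it asks that the Neveu-Schwarz representations of a rational theory appear, with their tensor structure, among the matrix bifactorisations of its potential.

For $x^d$ this was proved by Davydov, Ros Camacho and Runkel when $d$ is odd \cite{DRR}, and by Ros Camacho and Wasserman for all $d$ \cite{RW}. That is the case $\g=\mathfrak{sl}_2$. In higher rank, potentials have been found for certain cosets of hermitian symmetric type \cite{LVW,Gep2}, and Behr and Fredenhagen have proposed factorisations for the rational boundary conditions and defects of $SU(3)/U(2)$ \cite{BF1,BF2}. For $G/T$ in higher rank we know of no earlier proposal for a potential.

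We obtain one by allowing the variables not to commute. Put $d=k+h^\vee$. Our algebra $A$ has one generator $x_i$ for each simple root, subject to quantum Serre relations, and the potential is the central element
$$W=\sum_i x_i^{d_i},\qquad d_i=2d/(\alpha_i,\alpha_i).$$
For $\mathfrak{sl}_2$ this is $x^d\in\C[x]$. For $\mathfrak{sl}_3$ it is $x^d+y^d$, where, with $\eta=e^{2\pi i/d}$,
$$\eta x^2y-(1+\eta)xyx+yx^2=0=y^2x-(1+\eta)yxy+\eta xy^2 .$$
Write $\cns$ for the Neveu-Schwarz category of the coset (Definition \ref{cnsdef}).

\begin{thma}\label{A}
For every $\g$ and every $k\geq1$, the category $\cns$ is tensor equivalent to a full subcategory of the graded matrix bifactorisations of $W$, with morphisms of charge zero.
\end{thma}

This is Theorem \ref{defects} below. In particular, the root lattice part of each Verlinde category is a category of defects of $W$. For $G_2$, $F_4$ and $E_8$ this part is the whole Verlinde category.

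We reach the defects through the boundary conditions. As $W$ is primitive for a coproduct on $A$, the factorisations of $W$ that are graded by a finite group $\Gamma$ form a tensor category $\cat{D}$ themselves. Here we can compute morphisms of every charge (Theorem \ref{branes}):

\begin{thma}\label{B}
There is a fully faithful tensor functor $\cns\to\cat{D}$. The graded morphism spaces between its values are given by the chiral primaries of the coset, with their charges, parities and fusion multiplicities.
\end{thma}

The pair $(A,W)$ behaves like an isolated singularity, and the conformal field theory accounts for its whole category of boundary conditions (Theorem \ref{generation}):

\begin{thma}\label{C}
Every matrix factorisation in $\cat{D}$ is a direct summand of an iterated cone of shifts of objects of $\cns$.
\end{thma}

Our starting point is the use of module tensor categories \cite{HPT} in \cite{RW}. There a pointed category acts centrally. Here all of $\cns$ does, and this removes the need for a presentation by generators and relations. The main work is to show that the relations of the coset hold in $\cat{D}$: negligible modules become zero, and identification currents become the unit. Both follow from one statement about $x_i^{d_i}$, Lemma \ref{rankone}.

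Several ingredients have precedents. The algebra $A$ is the De Concini-Kac algebra \cite{DK} in Ringel's normalisation \cite{Rin}. Noncommutative matrix factorisations were studied in \cite{CCKM}, and hypersurfaces in quantum Borel algebras by Negron and Pevtsova \cite{NP}. Proposition \ref{kostant} is a form of Kostant's theorem at a root of unity (compare \cite{UGA}), and its proof follows Demazure's proof of Bott's theorem \cite{Dem}. Proposition \ref{vanishing} is a hypersurface analogue, for our even order roots of unity, of Ostrik's results on the supports of tilting modules \cite{Ost}.

Two questions remain. We do not compute the bulk ring of $(A,W)$, so we do not determine which modular invariant it describes. It would also be interesting to find potentials for the cosets by larger Levi subgroups.

\subsubsection*{Outline}
Section \ref{cft} describes $\cns$ and its chiral primaries. Section \ref{lg} introduces the potential, constructs the central functor and verifies the coset relations. The three theorems are proved in Section \ref{equiv}.

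\subsection{Preliminaries}
\subsubsection{Notation and conventions}
We work over $\C$. The Lie algebra $\g$ has simple roots $\alpha_i$, $N$ positive roots, Weyl group $\Wl$, Weyl vector $\rho$ and highest root $\theta$. We normalise $(\theta,\theta)=2$ and put $\alpha^\vee=2\alpha/(\alpha,\alpha)$. The root, weight, coroot and coweight lattices are $Q,P,Q^\vee,P^\vee$. We use
\begin{equation}\label{killing}
(\rho,\theta)=h^\vee-1,\qquad \sum_{\beta>0}(\beta,u)\beta=h^\vee u .
\end{equation}
The \emph{level} of a dominant weight $\Lambda$ is $(\Lambda,\theta)$, and $w\cdot\Lambda=w(\Lambda+\rho)-\rho$. Set
$$q^t=e^{\pi i t/d},\qquad \eta_i=q^{(\alpha_i,\alpha_i)}=e^{2\pi i/d_i},\qquad \Gamma=Q/dQ^\vee\cong\textstyle\prod_i\Z_{d_i}.$$
The group $\Wl\ltimes dQ^\vee$ has as fundamental alcove the strictly dominant $u$ with $(u,\theta)<d$.

\subsubsection{Quantum groups}
Let $U_q(\g)$ be the De Concini-Kac quantum group, with generators $E_i,F_i,K_i^{\pm1}$. Here $K_i$ acts on the weight $\mu$ by $q^{(\alpha_i,\mu)}$, and $\Delta(E_i)=E_i\otimes1+K_i\otimes E_i$. Let $U$ be the subalgebra generated by the $E_i$. Let $\cat{R}$ be the category of finite-dimensional weight modules over Lusztig's divided power form. The algebra $U_q(\g)$ acts on these, with $E_i^{d_i}$ acting as zero. We write $V_\mu$, $\nabla(\mu)$ and $T(\mu)$ for the simple, dual Weyl and indecomposable tilting modules.

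\begin{facts}\label{facts}
\begin{enumerate}
\item \cite[\S\S1,3]{DK} The algebra $U_q(\g)$ has a triangular decomposition, and $U$ is presented by the quantum Serre relations. Ordered monomials $E^{\mathbf n}$ in the root vectors $E_\beta$ form a basis of $U$. There is a $Q$-homogeneous filtration of $U$ whose associated graded algebra is a skew polynomial ring in the $E_\beta$. Sufficiently divisible powers of the $E_\beta$ are central.
\item \cite[Chapters 7, 8]{J1} The braiding of $\cat{R}$ has the form
\begin{equation}\label{rmatrix}
v\otimes m\mapsto\sum_{\mathbf n}t_{\mathbf n}\,q^{(\mathrm{wt}\,F^{(\mathbf n)}v,\ \mathrm{wt}\,E^{\mathbf n}m)}\,E^{\mathbf n}m\otimes F^{(\mathbf n)}v ,
\end{equation}
where $t_{\mathbf n}\neq0$ and the $F^{(\mathbf n)}$ form a PBW basis of divided powers. No divided powers act on $m$, so this defines a half-braiding of $V\in\cat{R}$ with every $P$-graded $U$-module.
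\item \cite{APW,AP} The linkage principle holds in $\cat{R}$ for the dot action of $\Wl\ltimes dQ^\vee$. For $\Lambda$ of level at most $k+1$ we have $V_\Lambda=\nabla(\Lambda)=T(\Lambda)$. A module $\nabla(\mu)$ has a finite resolution by tilting modules in its block. Translation functors are summands of tensoring with tilting modules, and act on good filtrations as in \cite[II.7.11--7.13, II.7.19]{J2}.
\end{enumerate}
\end{facts}

Wall-crossing functors exist for all walls, because every facet of the alcove has a weight in its interior. For the finite walls take $\rho$ minus a fundamental weight. For the affine wall take $\Lambda+\rho$ with $\Lambda$ of level $k+1$, which exists since $k+1\geq2$.

\section{The conformal field theoretical side}\label{cft}
In this section we describe the Neveu-Schwarz category through the categorical coset construction, as is done for $\mathfrak{sl}_2$ in \cite{DRR,RW}. We then recall the chiral primaries and determine which of them have charge zero.

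\subsection{The category $\cns$}
\subsubsection{The three factors}
The Kazama-Suzuki algebra is the commutant of the Cartan currents in the product of the level $k$ affine algebra of $\g$ with $2N$ free fermions. Its central charge is $c=3N-h^\vee\dim\g/d$. Three braided categories enter.

The first is the Verlinde category $\cat{C}_k$. We define it as the category of tilting modules in $\cat{R}$, modulo maps factoring through sums of $T(\mu)$ of level greater than $k$. It is a braided fusion category whose simple objects are the $V_\Lambda$ of level at most $k$ \cite{AP}. See \cite{Fin} for its comparison with integrable modules of the affine algebra.

The second is the category $\cat{V}$ of $P$-graded vector spaces, with trivial associator and braiding $q^{-(\lambda,\lambda')}$. It describes Fock modules of the Cartan currents, with reversed braiding. The third is the category $\mathbf{sVect}$ of super vector spaces, the Neveu-Schwarz sector of the fermions.

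\subsubsection{Coset construction}
Let $\cat{E}\subset\cat{C}_k\boxtimes\cat{V}\boxtimes\mathbf{sVect}$ be spanned by the simple objects $[\Lambda,\lambda,\epsilon]$ with $\Lambda-\lambda\in Q$. We omit $\epsilon\in\Z_2$ when it is zero.

Call $\gamma\in P^\vee$ \emph{minuscule} if $(\beta,\gamma)\in\{0,1\}$ for all $\beta>0$. Every $\gamma\in P^\vee$ is congruent modulo $Q^\vee$ to a unique minuscule $\bar\gamma$. The identification currents \cite{Gep1,LVW} are
$$B_\gamma=[k\bar\gamma,\,d\gamma,\,2(\rho,\gamma)].$$
They satisfy $B_\gamma\otimes B_{\gamma'}\cong B_{\gamma+\gamma'}$ and have trivial double braiding with all of $\cat{E}$. These isomorphisms can be chosen to make $B=\bigoplus_\gamma B_\gamma$ a commutative algebra. Two such choices differ by a symmetric $2$-cocycle on $P^\vee$, so they give isomorphic algebras.

\begin{df}\label{cnsdef}
The category $\cns$ is the tensor category of free $B$-modules on objects of $\cat{E}$. It has the objects of $\cat{E}$ and the morphism spaces $\bigoplus_\gamma\cat{E}(X,Y\otimes B_\gamma)$. Composition uses the multiplication of $B$. The tensor product of morphisms also uses the braiding, to move $B_\gamma$ to the right.
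\end{df}

The $B_\gamma$ act freely on simple objects, so this is a fusion category. Those with $\gamma\in Q^\vee$ replace $\cat{V}$ by the reversed representation category of the lattice $\sqrt d\,Q^\vee$. The remaining quotient is the field identification in the coset construction of \cite{FFRS}. For $\mathfrak{sl}_2$ we recover the category $\cat{C}_{\mathrm{NS}}(d)$ of \cite{RW}.

\subsection{Chiral primaries}
By \cite{LVW,HT}, the sector $(\Lambda,\lambda)$ contains a chiral primary exactly when $\lambda\equiv w\cdot\Lambda$ modulo $dQ^\vee$ for some $w\in\Wl$. It is then unique, with parity $\ell(w)$ and charge
$$s(\Lambda,w)=\ell(w)+\tfrac2d(\rho,w\cdot\Lambda).$$
We use this result only to interpret Theorem \ref{branes}. What the proofs need is the unitarity bound, which we check directly.

\begin{lem}\label{positivity}
Let $\Lambda$ have level at most $k$. Then $s(\Lambda,w)\geq0$. Equality holds exactly when $\Lambda=k\gamma$ with $\gamma$ minuscule and $w$ has inversion set $\{\beta>0:(\beta,\gamma)=1\}$. In that case $\ell(w)=2(\rho,\gamma)$ and $w\cdot\Lambda\equiv d\gamma$ modulo $dQ^\vee$.
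\end{lem}
\begin{proof}
Let $I=\{\beta>0:w\beta<0\}$ and $\sigma=\sum_{\beta\in I}\beta=\rho-w^{-1}\rho$. Then $2(\rho,\sigma)=|\sigma|^2$, which gives
$$d\,s(\Lambda,w)=\sum_{0<\beta\notin I}(\Lambda,\beta)+\sum_{\beta\in I}\bigl(k-(\Lambda,\beta)\bigr)+\bigl(h^\vee|I|-|\sigma|^2\bigr).$$
The two sums have non-negative terms. By Cauchy-Schwarz and Equation \eqref{killing},
$$|\sigma|^4=\Bigl(\sum_{\beta\in I}(\beta,\sigma)\Bigr)^2\leq|I|\sum_{\beta>0}(\beta,\sigma)^2=|I|\,h^\vee|\sigma|^2 .$$
So the last bracket is non-negative. It vanishes exactly when $\gamma=\sigma/h^\vee$ pairs to $1$ with the roots in $I$ and to $0$ with the other positive roots. The two sums then vanish exactly when $\Lambda=k\gamma$, and in that case $w\cdot\Lambda=w(k\gamma+\sigma)=d\,w\gamma$.

Conversely, let $\gamma$ be minuscule. The product of the longest elements of $\Wl$ and of the stabiliser of $\gamma$ has the stated inversion set, and $\sigma=h^\vee\gamma$ by Equation \eqref{killing}.
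\end{proof}

\section{The Landau-Ginzburg side}\label{lg}
We first define the potential and its category $\cat{D}$ of factorisations. We then map quantum group modules centrally to $\cat{D}$, compute their resolutions, and deduce the relations of the coset.

\subsection{Matrix factorisations}
\subsubsection{The potential}
Define a bilinear form on $Q$ by letting $\langle\alpha_i,\alpha_j\rangle$ be $(\alpha_i,\alpha_j)$ for $i<j$, half of this for $i=j$, and zero for $i>j$. Then $\langle\mu,\nu\rangle+\langle\nu,\mu\rangle=(\mu,\nu)$. The bicharacter
$$\chi(\mu,\nu)=q^{2\langle\mu,\nu\rangle}$$
descends to $\Gamma$. It is non-degenerate there, being triangular with diagonal entries $\eta_i$.

\begin{df}
The algebra $A$ is $U$ with the twisted product $a*b=q^{\langle\deg a,\deg b\rangle}ab$. We write $x_i$ for its generators and $A_+$ for its augmentation ideal, and put $W=\sum_ix_i^{d_i}$.
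\end{df}

The relations of $A$ are $\mathrm{ad}(x_i)^{1-(\alpha_j,\alpha_i^\vee)}x_j=0$ for $i\neq j$, where $\mathrm{ad}(x_i)a=x_ia-\chi(\alpha_i,\deg a)ax_i$. The $q$-binomial theorem gives $\mathrm{ad}(x_i)^{d_i}x_j=x_i^{d_i}x_j-x_jx_i^{d_i}$. Since $d_i\geq 1-(\alpha_j,\alpha_i^\vee)$, each $x_i^{d_i}$ is central.

By Facts \ref{facts}, $A$ and $A\otimes A^{\mathrm{op}}$ are Noetherian domains of finite global dimension. That of $A$ is at most $N$, and the degrees in $\Tor^A_j(\C,\C)$ are sums of $j$ distinct positive roots.

We give an element of degree $\beta$ the \emph{charge} $2(\rho,\beta)/d$, so that $W$ has charge $2$. The usual formula for the central charge, applied to the $N$ root vectors, gives $3\sum_{\beta>0}(1-2(\rho,\beta)/d)=c$.

\subsubsection{The category $\cat{D}$}
\begin{df}
A \emph{factorisation} is an $A$-module $X$, graded by a degree in $\Gamma$, a charge in $\mathbb{R}$ and a parity, with an odd $A$-linear map $D$ of degree $0$ and charge $1$ such that $D^2=W$. It is a \emph{matrix factorisation} if $X$ is free of finite rank, and \emph{minimal} if also $DX\subset A_+X$. The category $\cat{D}$ is the homotopy category of factorisations, modulo the thick subcategory generated by totalisations of short exact sequences.
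\end{df}

Morphisms in $\cat{D}$ are even, of degree and charge zero. We write $\Hom^*$ for the morphisms of degree zero and arbitrary charge and parity.

As $A$ has finite global dimension, every object of $\cat{D}$ is isomorphic to one with projective underlying module, and morphisms out of such an object are computed in the homotopy category \cite{Pos,BDFIK}. In particular $\cat{D}$ contains the homotopy category of matrix factorisations as a full subcategory. A matrix factorisation is homotopy equivalent to a minimal one, whose \emph{fibre} $\C\otimes_AX$ is the cohomology of the original fibre.

A module $M$ killed by $W$ is a factorisation with $D=0$. If $M$ is finitely generated, it is represented by a matrix factorisation obtained as follows. Take a minimal free resolution, place the $j$-th term in parity $j$, lower its charges by $j$, and add higher homotopies for $W$ to the differential. The construction \cite[Theorem 7.1]{Eis} uses only that $W$ is central.

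\subsection{$\cat{D}$ as a module tensor category}
\subsubsection{The monoidal structure}
We let $A$ act on a tensor product over $\C$ by
\begin{equation}\label{coproduct}
x_i(v\otimes m)=x_iv\otimes m+\chi(\alpha_i,\deg v)\,v\otimes x_im .
\end{equation}
By the $q$-binomial theorem, $W$ acts as $W\otimes1+1\otimes W$. With the Koszul sign rule, $D\otimes1+1\otimes D$ therefore makes a product of factorisations a factorisation. This product is exact in each variable, so $\cat{D}$ is monoidal, with unit $\one=\C$.

A $Q$-graded $U$-module becomes an $A$-module through $x_iv=q^{\langle\alpha_i,\deg v\rangle}E_iv$. This \emph{twisting} is a monoidal equivalence onto $Q$-graded $A$-modules, with structure map $v\otimes m\mapsto q^{\langle\deg v,\deg m\rangle}v\otimes m$.

\subsubsection{The central functor}
A \emph{pair} $(V,\lambda)$ consists of $\lambda\in P$ and a module $V\in\cat{R}$ with all weights in $\lambda+Q$. Pairs and their sums form a braided subcategory of $\cat{R}\boxtimes\cat{V}$. We define $F(V,\lambda)$ as the twist of the $U$-module $V$, in which a vector of weight $\mu$ is even, of degree $\mu-\lambda$ and of charge $2(\rho,\mu)/d$. This is a $Q$-graded $A$-module killed by $W$.

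\begin{prop}\label{central}
The functor $F$ is monoidal and lifts to a braided functor from pairs to the Drinfeld centre of $\cat{D}$. The half-braiding has the form
\begin{equation}\label{halfbraid}
v\otimes m\mapsto\sum\chi(\deg v',\deg m)\,q^{2(\lambda,\deg m)}\,am\otimes v',
\end{equation}
a finite sum over homogeneous $a\in A$ and $v'\in V$ that depend only on $v$.
\end{prop}
\begin{proof}
We start with $P$-graded $U$-modules. Equation \eqref{rmatrix} gives a braided functor from $\cat{R}$ to their centre. The one-dimensional module $\C_{-\lambda}$ of weight $-\lambda$ has the half-braiding $1\otimes m\mapsto q^{(\lambda,\mathrm{wt}\,m)}m\otimes1$, and this gives a braided functor from $\cat{V}$.

On the weight $\mu$ of $V$, the two braidings between $V$ and $\C_{-\lambda}$ are $q^{\mp(\mu,\lambda)}$. The images of the two functors thus centralise each other, and $(V,\lambda)\mapsto V\otimes\C_{-\lambda}$ is a braided functor to the centre. On pairs its values are $Q$-graded, so we may twist.

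Consider the term of the half-braiding containing $v'=F^{(\mathbf n)}v$. Before twisting, its dependence on $\nu=\deg m$ is through $q^{(\deg v'+2\lambda,\nu)}$. Twisting multiplies it by $q^{\langle\deg v',\nu\rangle-\langle\nu,\deg v'\rangle}$ and a constant. This gives Equation \eqref{halfbraid}.

That formula involves only the class of $\nu$ in $\Gamma$, since $(\lambda,Q^\vee)\subset\Z$. Every $\Gamma$-graded module is a quotient of a $Q$-graded one, so the formula is $A$-linear and satisfies the hexagon equations for all $\Gamma$-graded modules. It preserves charges and commutes with $A$-linear maps of degree zero, including $D$. Hence it descends to $\cat{D}$.
\end{proof}

We extend $F$ over $\mathbf{sVect}$ by sending the odd line to $\C$ in odd parity, with the Koszul sign as half-braiding.

\subsection{Resolutions}
\subsubsection{Reduction to one variable}
Fix a pair $(V,\lambda)$ and let $M=F(V,\lambda)$. We treat two cases together:
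\begin{enumerate}
\item[(a)] $X$ is the minimal $Q$-graded free resolution of $M$, with differential $D$;
\item[(b)] $X$ is a minimal matrix factorisation isomorphic to $M$ in $\cat{D}$.
\end{enumerate}
The \emph{shifted weight} of a homogeneous $b\in X$ is $\xi(b)=\rho-\lambda-\deg b$. It lies in $P$ in case (a), and in $P/dQ^\vee$ in case (b).

Fix $i$ and write $x=x_i$. Let $J$ be the ideal generated by the other $x_j$, so that $A/J=\C[x]$ and $W$ maps to $x^{d_i}$. Put $\pi X=X/JX$.

\begin{lem}\label{rankone}
The object $\pi X$ is a direct sum of pieces of rank two. Each has a homogeneous basis $a,b$ with $Da=x^lb$ and $1\leq l\leq d_i$, and
$$l=d_i\qquad\text{or}\qquad l\equiv(\xi(b),\alpha_i^\vee)\pmod{d_i}.$$
In case (b) we have $l<d_i$ and $Db=x^{d_i-l}a$, so the roles of $a$ and $b$ may be exchanged.
\end{lem}
\begin{proof}
The decomposition is the graded Smith normal form over $\C[x]$. In case (a), the central element $x^{d_i}$ kills $M$ and so acts null-homotopically. This excludes summands of rank one and gives $l\leq d_i$. In case (b), minimality gives $l<d_i$. It remains to prove the congruence.

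Call a graded $A$-module a \emph{$y$-module} if it carries an even operator $y$ of degree $-\alpha_i$ and charge $-2/d_i$ that commutes with $x_j$ for $j\neq i$ and satisfies
$$[y,x]v=\bigl(q^{2(\alpha_i,\lambda)}\chi(\alpha_i,\nu)-\chi(\nu,\alpha_i)^{-1}\bigr)v,\qquad \nu=\deg v.$$
This condition makes sense for $\Gamma$-graded modules. The commutation relation of $E_j$ with $F_i$ shows that $M$ is a $y$-module, with $yv$ a fixed constant times $q^{-\langle\nu,\alpha_i\rangle}F_iv$. Summing two geometric series gives
\begin{equation}\label{commutator}
[y,x^l]v=\kappa\,x^{l-1}v,\qquad \kappa\in\C^\times\cdot(\eta_i^l-1)\bigl(\eta_i^{\,l-(\rho-\lambda-\nu,\alpha_i^\vee)}-1\bigr).
\end{equation}
In particular $y$ commutes with $W$.

Let $v$ be a weight vector, and form the module freely generated by $v$ under $U$ and $F_i$. By the triangular decomposition, its twist is a $y$-module that is free over $A$ on the $y^nv$. Every $y$-module is a quotient of a sum of these.

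We use this to find $X'$, homotopy equivalent to $X$, with an operator $y$ as above that commutes with $D$. In case (a), take a resolution of $M$ by $A$-free $y$-modules.

In case (b), resolve $M$ by modules $L/WL$, with $L$ an $A$-free $y$-module. These are zero in $\cat{D}$ and have projective dimension at most one over $A$. The $N$-th syzygy $\Omega$ is therefore a $y$-module of projective dimension at most one, isomorphic to a shift of $M$ in $\cat{D}$. Choose an exact sequence of $y$-modules $0\to L'\to L\to\Omega\to0$ with $L$ free over $A$. Then $L'$ is projective, and the inclusion together with $W\colon L\to L'$ defines a factorisation isomorphic to $\Omega$. A shift of it is $X'$.

The operator $y$ preserves $JX'$, so it acts on $\pi X'$. Let $R$ be one of the pieces of $\pi X$. There are closed maps $\iota\colon R\to\pi X'$ and $p\colon\pi X'\to R$ with $p\iota$ homotopic to the identity. Since $R$ is minimal, $p\iota$ is invertible, and we may assume it is the identity. Apply $py$ to $D\iota a=x^l\iota b$. This gives
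$$D(py\iota a)=x^l\,py\iota b+\kappa\,x^{l-1}b .$$
By parity, $py\iota a\in\C[x]a$ and $py\iota b\in\C[x]b$. So $\kappa x^{l-1}b\in x^l\C[x]b$, which forces $\kappa=0$. Equation \eqref{commutator} finishes the proof.
\end{proof}

\subsubsection{The minimal resolution}
\begin{prop}\label{kostant}
Let $\Lambda$ have level at most $k+1$, and let $\lambda\in\Lambda+Q$. The minimal resolution of $F(V_\Lambda^*,-\lambda)$ has one generator for each $w\in\Wl$. It lies in homological degree $\ell(w)$ and has shifted weight $w(\Lambda+\rho)$.
\end{prop}
\begin{proof}
Let $t_j(\xi)$ count the generators in homological degree $j$ with shifted weight $\xi$. Filtering $V_\Lambda^*$ by one-dimensional modules shows that such a $\xi$ is a weight of $V_\Lambda$, plus $\rho$, minus a sum of distinct positive roots. It lies in the convex hull of $\Wl(\Lambda+\rho)$. Hence $|(\xi,\alpha_i)|\leq(\Lambda+\rho,\theta)\leq d$, that is, $|(\xi,\alpha_i^\vee)|\leq d_i$.

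Take a piece as in Lemma \ref{rankone} and put $m=(\xi(b),\alpha_i^\vee)$. The bound, applied to $b$ and to $a$, gives $m\leq d_i$ and $m-2l\geq-d_i$. In either alternative of the lemma this forces $m=l$. So $\xi(a)=s_i\xi(b)$, and $a$ and $b$ are distinguished by the sign of $(\xi,\alpha_i)$. It follows that
$$t_j(\xi)=0\ \text{ if }(\xi,\alpha_i)=0,\qquad t_j(\xi)=t_{j+1}(s_i\xi)\ \text{ if }(\xi,\alpha_i)>0 .$$
Thus $t_j$ vanishes on the orbit of any dominant weight that is not strictly dominant. For strictly dominant $\xi$ we get $t_j(\xi)=t_{j+\ell(w)}(w\xi)$. The resolution has length at most $N$, so the longest element of $\Wl$ shows that $t_j(\xi)=0$ for $j\neq0$.

Finally, $E_i^{(n)}$ acts as zero on $V_\Lambda^*$ for $n\geq d_i$, as its weights satisfy $|(\mu,\alpha_i)|<d$. This simple module is therefore generated over $U$ by its lowest weight vector, whose shifted weight is $\Lambda+\rho$.
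\end{proof}

For $\Lambda$ of level at most $k$, the weights $w(\Lambda+\rho)$ are distinct modulo $dQ^\vee$. The matrix factorisation built on this resolution is then minimal, because the constant part of $D$ is odd and preserves degrees. The generator indexed by $w$ has degree $\lambda-w\cdot\Lambda$ and charge $-s(\Lambda,w)$. Since $F$ preserves duals, we obtain
\begin{equation}\label{spectrum}
\Hom^*(\one,F(V_\Lambda,\lambda))=\Hom^*(F(V_\Lambda^*,-\lambda),\one)=\bigoplus_{w\cdot\Lambda\equiv\lambda \bmod dQ^\vee}\C\,e_w ,
\end{equation}
where $e_w$ has charge $s(\Lambda,w)$ and parity $\ell(w)$. The sum has at most one term.

\subsection{The relations of the coset}
\subsubsection{Negligible modules}
We say that $V$ \emph{vanishes} if $F(V,\lambda)\cong0$ in $\cat{D}$. This does not depend on $\lambda$. It passes to direct summands and to tensor products with arbitrary modules.

\begin{prop}\label{vanishing}
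If $\mu$ has level greater than $k$, then $T(\mu)$ vanishes. Consequently $F$ induces a braided functor from $\cat{E}$ to the centre of $\cat{D}$.
\end{prop}
\begin{proof}
First let $\Lambda$ have level $k+1$. Let $S$ be the set of shifted weights in the fibre of a minimal matrix factorisation for $V_\Lambda^*$. By Proposition \ref{kostant}, $S$ lies in the orbit $\Wl(\Lambda+\rho)$ modulo $dQ^\vee$.

By case (b) of Lemma \ref{rankone}, $S$ is stable under every $s_i$, and no $\xi\in S$ has $(\xi,\alpha_i^\vee)\equiv0$ modulo $d_i$. Now choose $w$ such that $w\theta$ is a simple root $\alpha_i$. Then $(w(\Lambda+\rho),\alpha_i^\vee)=d=d_i$, so $S$ is empty. As duality preserves levels, every simple module of level $k+1$ vanishes.

For general $\mu$, choose a dominant alcove, other than the fundamental one, whose closure contains $\mu+\rho$. A minimal gallery leading to it from the fundamental alcove stays dominant, and first crosses the wall $(u,\theta)=d$. Apply the corresponding wall-crossing functors to the trivial module, and then translate to the block of $\mu$.

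The result is a tilting module with highest weight $\mu$, so it has $T(\mu)$ as a summand. The first translation in the process produces a simple module of level $k+1$. Every later one is a summand of a tensor product. So $T(\mu)$ vanishes.
\end{proof}

\subsubsection{Field identifications}
\begin{prop}\label{identification}
We have $F(B_\gamma)\cong\one$ for all $\gamma\in P^\vee$. Any other simple $X\in\cat{E}$ has $\cat{D}(\one,FX)=0$.
\end{prop}
\begin{proof}
By Equation \eqref{spectrum} and Lemma \ref{positivity}, the $B_\gamma$ are exactly the simple objects with $\cat{D}(\one,FX)\neq0$.

Let $X$ and $K$ be the minimal matrix factorisations for $F(B_\gamma)^*$ and $\one$. Both have $|\Wl|$ generators, in distinct degrees. A non-zero morphism between them is a closed map $f\colon X\to K$ that is non-zero on the degree zero part of the fibre. Let $S\subset\Gamma$ be the set of degrees in which $f$ is non-zero on fibres.

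Take $\nu\in S$ and fix $i$. Let $(a,b)$ and $(a',b')$ be the pieces of $\pi X$ and $\pi K$ with $\deg b=\deg b'=\nu$. Since $(d\gamma,\alpha_i^\vee)\in d_i\Z$, Lemma \ref{rankone} gives both pieces the same exponent $l\equiv(\rho-\nu,\alpha_i^\vee)$.

The component of $f$ between these pieces has the form $a\mapsto ua'$, $b\mapsto vb'$, with $u,v\in\C[x]$ and $v(0)\neq0$. It commutes with $D$, so $u=v$. Therefore $\nu+l\alpha_i\in S$. This says that $\rho-S$ is stable under $\Wl$. It contains $\rho$, so $S$ has $|\Wl|$ elements. Thus $f$ is bijective on fibres, and is an isomorphism by Nakayama's lemma.
\end{proof}

\section{The tensor equivalence}\label{equiv}
We now have a central functor from $\cat{E}$ to $\cat{D}$ (Proposition \ref{vanishing}) that trivialises the identification currents (Proposition \ref{identification}), and we know its morphisms of all charges (Equation \eqref{spectrum}). We assemble these results, first for boundary conditions and then for defects.

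\subsection{Boundary conditions}
\begin{thm}\label{branes}
The functor $F$ induces a fully faithful tensor functor $\cns\to\cat{D}$. The space $\Hom^*(F[\Lambda_1,\lambda_1],F[\Lambda_2,\lambda_2])$ has a basis with $N_{\Lambda\Lambda_1}^{\Lambda_2}$ elements of charge $s(\Lambda,w)$ and parity $\ell(w)$ for each $(\Lambda,w)$ with $w\cdot\Lambda\equiv\lambda_2-\lambda_1$ modulo $dQ^\vee$. Here $N_{\Lambda\Lambda_1}^{\Lambda_2}$ are the fusion coefficients of $\cat{C}_k$.
\end{thm}
\begin{proof}
Choose isomorphisms $f_\gamma\colon F(B_\gamma)\to\one$, with $f_0$ the identity. For $Y\in\cat{E}$, the half-braiding of $FY$ is natural with respect to $f_\gamma$. Writing $c$ for the braiding of $\cat{E}$, this says
\begin{equation}\label{compat}
(f_\gamma\otimes1)\circ F(c_{Y,B_\gamma})=1\otimes f_\gamma .
\end{equation}

The functor $F$ is bijective on the one-dimensional space $\cat{E}(B_\gamma\otimes B_{\gamma'},B_{\gamma+\gamma'})$. So there is a unique $m_{\gamma,\gamma'}$ in it with $f_{\gamma+\gamma'}\circ F(m_{\gamma,\gamma'})=f_\gamma\otimes f_{\gamma'}$. These maps define an associative multiplication on $B$, which is commutative by Equation \eqref{compat}. By the uniqueness noted before Definition \ref{cnsdef}, we may use this multiplication to define $\cns$.

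Send $u\colon X\to Y\otimes B_\gamma$ to $(1\otimes f_\gamma)\circ F(u)$. This respects composition by the choice of $m$. It respects tensor products by Equation \eqref{compat}, since $c_{B_\gamma,Y}=c_{Y,B_\gamma}^{-1}$.

By rigidity and semisimplicity, both remaining claims reduce to morphisms from the unit to a simple object. They then follow from Proposition \ref{identification} and Equation \eqref{spectrum}.
\end{proof}

\begin{thm}\label{generation}
Every matrix factorisation in $\cat{D}$ is a direct summand of an iterated cone of shifts of the objects $F[0,\lambda]$. In particular, $\Hom^*$ between any two matrix factorisations is finite-dimensional.
\end{thm}
\begin{proof}
We first show that, for dominant $\gamma\in Q^\vee$, the image of $\nabla(d\gamma)$ in $\cat{D}$ is isomorphic to a one-dimensional factorisation. Follow a minimal gallery from $\rho$ to $d\gamma+\rho$. Each step gives an exact sequence
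$$0\to\nabla(\mu)\to\Theta\nabla(\mu)\to\nabla(\mu')\to0,$$
with $\Theta$ a wall-crossing functor. The middle term is a summand of a tensor product with some $\nabla(\mu'')$, where $\mu''+\rho$ lies on a wall. All tilting modules in the block of $\mu''$ have level greater than $k$. So $\nabla(\mu'')$ vanishes by Proposition \ref{vanishing}, and the outer terms agree in $\cat{D}$ up to a shift. The claim follows by induction.

Next, let $z\in A_+$ be central and homogeneous, with degree in $dQ^\vee$. We show that $z$ acts as zero on every $X\in\cat{D}$. Let $\lambda\in dQ^\vee$ be the lowest weight of $\nabla(d\gamma)$. Put $Y=F(\nabla(d\gamma),\lambda)$, with charges shifted so that the lowest weight vector $v_0$ has charge zero.

The projection $\varepsilon\colon Y\to\C$ onto the line through $v_0$ is $A$-linear. Composing the half-braiding with $1\otimes\varepsilon$ gives a morphism $\phi_X\colon Y\otimes X\to X$. By Equation \eqref{halfbraid}, it has the form $v\otimes m\mapsto\varphi(v)m$ for a linear map $\varphi\colon Y\to A$ that preserves $Q$-degrees. The half-braiding is $A$-linear on the module $A$, which gives
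$$\varphi(x_iv)=\mathrm{ad}(x_i)\varphi(v).$$

By Equation \eqref{rmatrix}, the PBW coordinates of $\varphi(v)$ are non-zero multiples of $\varepsilon(F^{(\mathbf n)}v)$. The functional $\varepsilon$ generates the Weyl module dual to $\nabla(d\gamma)$, so $\varphi$ is injective. If all $(\gamma,\alpha_i)$ are large, Weyl's character formula shows that $Y$ and $A$ have the same dimension in the degree of $z$. We may then write $z=\varphi(v)$.

Both $1$ and $z$ are killed by every $\mathrm{ad}(x_i)$, so $v_0$ and $v$ are killed by $A_+$. The vector $v_0$ splits $\varepsilon$, making $\one$ a summand of $Y$. By the first paragraph both have minimal rank $|\Wl|$, so $Y\cong\one$.

The vector $v$ defines an element of $\Hom^*(\one,Y)$ of positive charge. This element is zero by Equation \eqref{spectrum}. But multiplication by $z$ on $X$ is $\phi_X\circ(v\otimes1)$, so it is zero as well.

Now take $z_1,\dots,z_N$ to be central powers of the root vectors, with degrees in $dQ^\vee$. The algebra $A$ is free of finite rank over $\C[z_1,\dots,z_N]$. Taking cones of the $z_j$ in turn shows that a matrix factorisation $X$ is a summand of $X/(z_1,\dots,z_N)X$. This quotient is finite-dimensional. Its filtration by charge has subquotients on which $A_+$ and $D$ act as zero, and these are sums of shifts of the $F[0,\lambda]$.
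\end{proof}

\subsection{Defects}
Let $\cat{B}$ be defined like $\cat{D}$, using $A$-bimodules and the potential $W\otimes1-1\otimes W$. Its objects are graded by charge and parity only. Those that are free of finite rank over $A\otimes A^{\mathrm{op}}$ are the \emph{matrix bifactorisations}. The category $\cat{B}$ is monoidal under the derived tensor product over $A$, with unit $A$.

For $X\in\cat{D}$ put $GX=X\otimes A$. The left action is given by Equation \eqref{coproduct}, and the right action is multiplication on $A$. This is a bifactorisation, free as a right module, and
$$GX\otimes_AGY=G(X\otimes Y).$$
So $G\colon\cat{D}\to\cat{B}$ is a tensor functor. If $X$ is a finite-dimensional module killed by $W$, then $GX$ is finitely generated, and is therefore represented by a matrix bifactorisation.

\begin{thm}\label{defects}
For every $\g$ and $k\geq1$, the tensor functor $GF\colon\cns\to\cat{B}$ is fully faithful. It is thus a tensor equivalence onto a full subcategory of the matrix bifactorisations of $W$.
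\end{thm}
\begin{proof}
By rigidity it suffices to show that, for simple $X$, the space $\cat{B}(A,GFX)$ is one-dimensional if $X$ is the unit and is zero otherwise. Put $M=F(V_\Lambda,\lambda)$. We study morphisms $A\to GM$ of charge zero and either parity.

Let $\cat{D}'$ be the version of $\cat{D}$ without the $\Gamma$-grading. Regard $M$ as a bimodule on which $A_+$ acts as zero from the right. By adjunction, bimodule morphisms $A\to M$ are morphisms $\C\to M$ in $\cat{D}'$. Summing Equation \eqref{spectrum} over all degrees, these have a basis $e_w$, $w\in\Wl$, of charges $s(\Lambda,w)\geq0$.

Filter the sub-bimodule $M\otimes A_+\subset GM$ by the charge of the second factor. The subquotients are sums of copies of $M$ with strictly raised charge, so they receive no morphisms of charge zero from $A$. Neither does a sufficiently deep term of the filtration, since $A$ is represented by a bifactorisation of finite rank. Hence, in charge zero,
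\begin{equation}\label{injection}
\Hom_{\cat{B}}(A,GM)\longrightarrow\Hom_{\cat{D}'}(\C,M),\qquad f\mapsto f\otimes_A\C,
\end{equation}
is injective.

By Lemma \ref{positivity}, the target is zero unless $\Lambda=k\gamma$ with $\gamma$ minuscule. In that case we can tensor with an identification current, and so assume $\Lambda=0$. As $k\geq1$, the target then consists of the even scalars. This settles the case $\lambda\in dQ^\vee$, and excludes odd morphisms for all $\lambda$.

It remains to show that a non-zero $f\colon A\to GM$ forces $\lambda\in dQ^\vee$. The bimodule $GM$ is $A$ with left action twisted by the automorphism $g\colon x_i\mapsto\chi(\alpha_i,\lambda)^{-1}x_i$. So $f$ gives a natural transformation from the identity of $\cat{D}'$ to the twist by $g$, compatible with shifts. By the injectivity in Equation \eqref{injection}, its value on $\C$ is a non-zero scalar.

Naturality now shows that twisting by $g$ fixes all endomorphisms of $\C$ in $\cat{D}'$, of any charge and parity. But it multiplies $e_{s_i}$, which has degree $-\alpha_i$, by $\chi(\alpha_i,\lambda)^{\pm1}$. Therefore $\chi(\alpha_i,\lambda)=1$ for all $i$, and $\lambda\in dQ^\vee$ by the non-degeneracy of $\chi$.
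\end{proof}

\begin{rmk}
Take $\g=\mathfrak{sl}_2$, and let $V$ be simple of dimension $l+1$. Then $F(V,\lambda)$ is a Jordan block for $x$, in degrees $m\alpha,\dots,(m+l)\alpha$ for some $m$. Writing $y$ for the right action, we find
$$GF(V,\lambda)\cong\C[x,y]\Big/\prod_{j=m}^{m+l}(x-\eta^jy).$$
This is the permutation type matrix factorisation $P_{m;l}$. Theorem \ref{defects} thus specialises to the equivalence of \cite{DRR,RW}, up to the sign convention for the $U(1)$ label.
\end{rmk}

\end{document}
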